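# Global regularity for the logarithmically supercritical wave equation in three dimensions without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global regularity, uniform bounds and scattering for $u_{tt}-\Delta u+u^5\log(2+u^2)=0$ on $\mathbb R^{1+3}$, for large data with no symmetry. More generally, we treat $u^5g(u)$ for slowly varying $g$ with $\int^\infty \frac{ds}{s\,g(s)}=\infty$. For radial data the weaker condition $\int^\infty \frac{ds}{s\,g(s)^{1/3}}=\infty$ suffices, which allows $g(u)=\log^3(2+u^2)$.

## 1. Introduction

We study real solutions of
$$u_{tt}-\Delta u+f(u)=0,\qquad f(u)=u^5g(u),\qquad (t,x)\in\mathbb R\times\mathbb R^3,\tag{1.1}$$
with data in $\mathcal H=(\dot H^1\cap\dot H^2)\times H^1$. The equation is energy-supercritical when $g$ is unbounded.

### Previous results

For $g=1$, global regularity is due to Struwe [St] for radial data and to Grillakis [Gr] in general; see also [SS]. To our knowledge, the best results for unbounded $g$ are the following.

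* **Without symmetry**, Roy [Ro] proved global regularity and a uniform $\mathcal H$ bound for $g(u)=(\log\log(10+u^2))^c$ with $0<c<8/225$.
* **For radial data**, Tao [T2] treated $g(u)=\log(2+u^2)$. Shih [Sh] extended this to $g(u)=\log^c(2+u^2)$ with $0<c\le4/3$.

In related work, Bulut and Dodson [BD] treated a logarithmically supercritical equation in higher dimension under a partial symmetry. Colombo and Haffter [CH] treated the power $5+\delta$, with $\delta$ depending on the size of the data.

### New results

Throughout, $g$ is smooth, even, and nondecreasing on $[0,\infty)$. We assume that for some $A\ge1$,
$$A^{-1}\le g(0)\le g(2)\le A,\qquad sg'(s)\le Ag(s),\qquad g(s^2)\le Ag(s)\qquad(s\ge0).\tag{G}$$
All the functions $g$ named in this introduction satisfy (G).

**Theorem 1.** *Assume (G) and*
$$\int_1^\infty\frac{ds}{s\,g(s)}=\infty.\tag{1.2}$$
*For all data with $\mathcal H$ norm at most $D$, equation (1.1) has a unique global solution $(u,u_t)\in C(\mathbb R;\mathcal H)$, and*
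$$\sup_{t\in\mathbb R}\|(u,u_t)(t)\|_{\mathcal H}+\|u\|_{L^4_tL^{12}_x(\mathbb R\times\mathbb R^3)}\le C(g,D).\tag{1.3}$$
*The solution scatters in $\mathcal H$ as $t\to\pm\infty$. All smooth data give global smooth solutions.*

**Theorem 2.** *For radial data, the conclusions of Theorem 1 hold with (1.2) replaced by*
$$\int_1^\infty\frac{ds}{s\,g(s)^{1/3}}=\infty.\tag{1.4}$$

Theorem 1 extends Roy's theorem to every $c>0$ and removes the symmetry assumption from Tao's theorem. It also allows faster growth, such as $g(u)=\log(2+u^2)\log\log(10+u^2)$. Theorem 2 raises the radial exponent from $4/3$ to $3$, endpoint included. We do not claim that either condition is optimal.

### Method

Roy's proof adapts Tao's spacetime bound [T1], which is exponential in the energy. Propagating regularity costs a second exponential, which explains the double logarithm. We instead bound $u$ pointwise through Kirchhoff's formula, as in [St, Gr]. There are three steps.

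1. On the backward light cone of a point, the scaling identity gives a normalized flux $\epsilon(2^{-k})$ at each dyadic scale. These fluxes are summable. Hence (1.2) gives a scale at which $g(2^k)E\,\epsilon(2^{-k})$ is small, where $E$ is the energy.
2. On each inner cone, we combine the energy flux with the scaling flux, which carries an angular weight. One such scale then bounds $u$ at the vertex, provided $|u|\le2^{16k}$ at that scale.
3. If this proviso fails at some point, a Lorentz boost there gives a cone of small energy, and hence a counterexample at a much finer scale. For a smooth solution this cannot continue indefinitely.

The scaling identity is classical; see [St, Gr, SS, BG]. The far-field bound (2.10) is a version of the "asymptotic stability" estimate of [T1, Ro]. The divergence of $\sum1/\log 2^k$ is also what closes the argument in [T2].

Apart from standard local theory and Strichartz estimates [So], we use one outside result, and only to pass from the $L^\infty$ bound to (1.3):

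> **(Q)** [T1] Smooth, spatially compactly supported solutions of $V_{tt}-\Delta V+V^5=0$ are global, and $\|V\|_{L^4_tL^{12}_x}$ is bounded by a nondecreasing function of the energy.

## 2. Estimates on light cones

Constants $C$, and those implicit in $\lesssim$, depend only on $A$ unless stated otherwise. Put
$$\sigma=\tfrac1{32},\qquad\lambda_k=g(2^k),\qquad F(u)=\int_0^uf.$$
By (G), $\lambda_{2k}\le A\lambda_k$. Thus $\lambda_k\lesssim k^C$ for $k\ge1$, and $g(s)\lesssim s^\sigma$ for $s\ge1$. Since $g(as)\le A\max(g(a),g(s))$, we get
$$g(as)\lesssim g(a)s^\sigma\qquad(a>0,\ s\ge1).\tag{2.1}$$
Also $6F\le uf\le(6+A)F$. Hence $u^6\lesssim F$, and
$$|uf(u)|\lesssim F(u),\qquad |f(u)|\lesssim g(u)^{1-q}|u|^{5-6q}F(u)^q\quad(0\le q\le\tfrac56).\tag{2.2}$$
Conditions (1.2) and (1.4) say that $\sum\lambda_k^{-1}=\infty$ and $\sum\lambda_k^{-1/3}=\infty$, respectively.

We reverse time, so that domains of dependence become the compact cones
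$$\Gamma_R=\{(t,x):|x|\le t\le R\}.$$
In Sections 2–4, $u$ is a smooth solution of (1.1) on $\Gamma_R$. Let $w(x)=u(|x|,x)$. For $0<b\le R$ define
$$e(b)=\int_{|x|\le b}\Big(\tfrac12|\nabla_{t,x}u|^2+F(u)\Big)(b,x)\,dx,\qquad
\epsilon(b)=\frac1b\int_{|x|\le b}|x|\Big(\partial_rw+\frac w{|x|}\Big)^2dx.$$
The letter $E$ denotes a positive upper bound for $e(R)$.

### 2.1. Two currents

Let $\langle\cdot,\cdot\rangle$ be the Minkowski product of signature $(+,-,-,-)$. For a covector $\xi$, put
$$Q_\xi(Z,V)=\xi(Z)\xi(V)-\tfrac12\langle Z,V\rangle\langle\xi,\xi\rangle .$$
If $Z$ and $V$ are future causal, this is a nonnegative quadratic form in $\xi$ (the dominant energy condition). With $S=(t,x)$ and $\xi=du+u\,dt/t$, define
$$T(Z,V)=Q_{du}(Z,V)+\langle Z,V\rangle F(u),\qquad
P(V)=Q_\xi(S,V)+\langle S,V\rangle\Big(F(u)+\frac{u^2}{t^2}\Big).$$

For $\theta\in S^2$ write $L=(1,\theta)$. Given $Y=(t,x)$, integrands in $ds\,d\theta$ are always evaluated at $Y+sL$.

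**Lemma 3.** *The function $e$ is nondecreasing, and $e(b)=\int_{|x|\le b}(\frac12|\nabla w|^2+F(w))\,dx$. For $Y=(t,x)\in\Gamma_b$,*
$$\int_{S^2}\int_0^{b-t}T(\partial_t,L)\,s^2ds\,d\theta\le e(b),\qquad
\int_{S^2}\int_0^{b-t}P(L)\,s^2ds\,d\theta\le b\,\epsilon(b).\tag{2.3}$$
*Moreover,*
$$\int_{|x|\le b}P(\partial_t)(b,x)\,dx\le b\,\epsilon(b).\tag{2.4}$$

*Proof.* By the energy identity, the first integral in (2.3) is the energy in the ball $B(x,b-t)\subset B(0,b)$ at time $b$. Since $T(\partial_t,L)=\frac12|\theta u_t+\nabla u|^2+F$, the statements about $e$ follow.

The classical scaling current $P_0(V)=T(S,V)+u\,du(V)$ satisfies
$$\partial_t[P_0(\partial_t)]-\sum_i\partial_i[P_0(\partial_i)]=4F-uf\le0.$$
Expanding the definitions gives
$$(P-P_0)(\partial_t)=\operatorname{div}\frac{xu^2}{2t},\qquad (P-P_0)(\partial_i)=\partial_t\frac{x_iu^2}{2t},$$
so $P$ satisfies the same identity. Integrating it over $Y+\Gamma_{b-t}$ gives
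$$\int_{S^2}\int_0^{b-t}P(L)s^2ds\,d\theta=\int_{B(x,b-t)}P(\partial_t)(b,\cdot)+\iint_{Y+\Gamma_{b-t}}(uf-4F).$$
This also holds for $Y=0$, because $P=O(1/t)$ near the vertex. Both integrands on the right are nonnegative, so the right side is largest when $Y=0$. In that case $S=sL$ and $P(L)=s\,\xi(L)^2$, so the left side equals $b\epsilon(b)$. ∎

### 2.2. Summability over scales

Define
$$\epsilon^*(\tau)=\sup_{0<b\le R}\epsilon(b)\min(b/\tau,\tau/b)^\sigma .$$

**Lemma 4.** *If $K\in\mathbb Z$ and $2^{-K}\le R$, then*
$$\sum_{k\ge K}\epsilon^*(2^{-k})\lesssim E+(2^KR)^{-\sigma}E^{1/3}.$$

*Proof.* Let $\bar w$ be the mean of $w$ on $B(0,R)$, and put $G=(\partial_rw+(w-\bar w)/|x|)^2$. Lemma 3 and the Hardy and Poincaré inequalities give $\int_{B(0,R)}G\lesssim E$. Hölder's inequality gives $\bar w^2\lesssim E^{1/3}/R$. Therefore
$$\epsilon(b)\lesssim\int_{|x|\le b}\frac{|x|}bG\,dx+\frac bRE^{1/3}.$$
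The function $b\mapsto b^{-1}\min(b/\tau,\tau/b)^\sigma$ is decreasing, so
$$\epsilon^*(\tau)\lesssim\int_{|x|\le R}\min(|x|/\tau,\tau/|x|)^\sigma G\,dx+(\tau/R)^\sigma E^{1/3}.$$
Now sum over $\tau=2^{-k}$. ∎

### 2.3. An angular estimate

For $Y=(t,x)\in\Gamma_b$, put
$$\phi_b(\theta)=\int_0^{b-t}F(u(Y+sL))\,s^2ds .$$
Along each ray, $\langle S,L\rangle=t-x\cdot\theta$ is constant. Hence (2.3) gives
$$\int_{S^2}\phi_b\le e(b)\le E,\qquad\int_{S^2}(t-x\cdot\theta)\phi_b\le b\,\epsilon(b).\tag{2.5}$$

**Lemma 5.** *For $t>0$ and $\frac58\le q\le\frac56$,*
$$\int_{S^2}\phi_b^q\lesssim E^{2q-1}\big(b\,\epsilon(b)/t\big)^{1-q}.\tag{2.6}$$

*Proof.* Take $h>b\epsilon(b)/t$. Set $\alpha=h/E$ and $W(\theta)=\alpha+1-x\cdot\theta/t$. By (2.5), $\int W\phi_b\le2h$.

Write $x=|x|\nu$ with $\nu\in S^2$. Then $W\ge\alpha+\frac12(1-\nu\cdot\theta)$. Since $q/(1-q)\ge5/3$,
$$\int_{S^2}W^{-q/(1-q)}\lesssim\alpha^{(1-2q)/(1-q)}.$$
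Hölder's inequality gives $\int\phi_b^q\lesssim h^q\alpha^{1-2q}=E^{2q-1}h^{1-q}$. Let $h$ decrease to $b\epsilon(b)/t$. ∎

### 2.4. Kirchhoff's formula

For $Y=(t,x)\in\Gamma_R$, define
$$N_Ru(Y)=\frac1{4\pi}\int_{S^2}\int_0^{R-t}|f(u(Y+sL))|\,s\,ds\,d\theta.\tag{2.7}$$
Hölder's inequality on each ray gives, for $0<d\le b-t$,
$$\int_d^{b-t}F^{5/6}s\,ds\lesssim d^{-1/2}\phi_b^{5/6},\qquad\int_0^{b-t}F^{5/8}s\,ds\lesssim b^{1/8}\phi_b^{5/8}.\tag{2.8}$$
For any $a>0$, (2.2) gives $|f|\lesssim g(a)^{1/6}F^{5/6}+F/a$. So the part of (2.7) with $d\le s\le b-t$ is
$$\lesssim g(a)^{1/6}d^{-1/2}\int_{S^2}\phi_b^{5/6}+\frac E{ad}.\tag{2.9}$$
Taking $a=1$ and $b=R$, the part with $s\ge d$ is
$$\lesssim(1+E)(d^{-1/2}+d^{-1}).\tag{2.10}$$

**Definition.** A smooth solution $u$ on $\Gamma_R$ has *type* $(R,E,B)$ if $e(R)\le E$ and
$$|u(Y)|\le B+N_Ru(Y)\qquad\text{for all }Y\in\Gamma_{R/2}.$$

Here is the basic example. Let $U$ be a smooth solution of the Cauchy problem with energy at most $E$, and let $U_{\rm lin}$ be the free wave with the same data. Let $t_*$ be in the interval of existence, let $0<R\le t_*$, and put $u(t,x)=U(t_*-t,x_*+x)$. By Kirchhoff's formula and (2.10), applied on $\Gamma_{t_*}$, $u$ has type $(R,E,B)$ with
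$$B=\sup_{[t_*-R,t_*]\times\mathbb R^3}|U_{\rm lin}|+C(1+E)(R^{-1/2}+R^{-1}).\tag{2.11}$$

## 3. A regularity criterion at one scale

**Proposition 6.** *There is $\delta=\delta(A)\in(0,1)$ with the following property. Let $u$ have type $(R,E,B)$, let $R/\tau\ge8$ be a power of two, and put $a=(E/\tau)^{1/2}$. Suppose that $B\le a$, and that for some $\lambda\ge g(a)$,*
$$\lambda E\,\epsilon^*(\tau)\le\delta,\qquad g(u)\le\lambda\ \text{ on }\ \Omega:=\Gamma_{2\tau}\cap\{t\ge\tau/2\}.$$
*Then $|u(0)|\lesssim(1+\lambda E^2)a$.*

*Proof.* By Lemma 5, for $Y=(t,x)\in\Gamma_b$ with $t>0$,
$$\lambda^{1-q}\int_{S^2}\phi_b^q\lesssim E^{3q-2}\Big(\delta\,\frac bt\,\max(b/\tau,\tau/b)^\sigma\Big)^{1-q}.\tag{3.1}$$
We use this with $q=5/6$, $2/3$ and $5/8$ in turn.

**Step 1: the far field.** We claim that for $Y\in\Gamma_{2\tau}$ with $t>0$, and $0<d\le\tau$, the part of $N_Ru(Y)$ with $s\ge d$ is
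$$\lesssim a\,(\tau/d)(\tau/t)^{1/6}.\tag{3.2}$$
For the portion $t+s\le4\tau$, this follows from (2.9) and (3.1) with $b=4\tau$, since $E=a^2\tau$.

Split the remainder into the portions $b/2<t+s\le b$, for $b=8\tau,16\tau,\dots,R$. On each of them $s\ge b/4$. By (2.9) and (3.1), each contributes
$$\lesssim a(\tau/b)^{\frac12-\frac{1+\sigma}6}(\tau/t)^{1/6}+a\tau/b.$$
Summing over $b$ proves (3.2).

**Step 2: the scale $\tau$.** Let $\mathcal M=\max_\Omega(2-t/\tau)|u|$. Take $Y\in\Omega$ with $\omega=2-t/\tau>0$, and put $d=\omega\tau/2$. For $s\le d$, the point $Y+sL$ lies in $\Omega$, and $|u|\le m:=2\mathcal M/\omega$ there.

For any $\ell>0$, split the ray at $s=\ell$. Then (2.2) and (2.8) give
$$\int_0^d|f(u)|s\,ds\lesssim\lambda m^5\ell^2+\lambda^{1/6}\phi_{2\tau}^{5/6}\ell^{-1/2}.$$
Optimizing in $\ell$ bounds this by $Cm\lambda^{1/3}\phi_{2\tau}^{2/3}$. By (3.1), its integral over $S^2$ is $\lesssim\delta^{1/3}m$.

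Adding $B$ and (3.2), and multiplying by $\omega$, we obtain $\mathcal M\lesssim a+\delta^{1/3}\mathcal M$. For small $\delta$ it follows that
$$|u|\lesssim a\quad\text{on }\Gamma_\tau\cap\{t\ge\tau/2\}.\tag{3.3}$$

**Step 3: smaller scales.** For $0<\rho\le\tau/2$, put
$$\mathcal K(\rho)=1+\max_{\Gamma_\tau\cap\{t\ge\rho\}}(t/\tau)^{3/8}|u|/a .$$
This function is continuous, and $\mathcal K(\tau/2)\lesssim1$ by (3.3).

Take $Y$ with $\rho\le t\le\tau/2$. By (3.2), the part $s\ge\tau/2$ of $N_Ru(Y)$ is $\lesssim a(\tau/t)^{3/8}$. Cover the remainder by the portions $b/2<t+s\le b$, for $b=\tau,\tau/2,\dots$ with $b\ge t$. On such a portion, by (2.1),
$$|u|\le a\mu_b,\qquad g(u)\lesssim\lambda\mu_b^\sigma,\qquad\text{where }\mu_b=2\mathcal K(\rho)(\tau/b)^{3/8}.$$
By (2.2), (2.8) and (3.1) with $q=5/8$, the portion contributes at most a constant times
$$\mu_b^{3\sigma/8}(a\mu_b)^{5/4}b^{1/8}\lambda^{3/8}\int_{S^2}\phi_b^{5/8}
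\ \lesssim\ a\Big(\frac\tau t\Big)^{3/8}\delta^{3/8}\mu_b^{\frac54+\frac{3\sigma}8}\Big(\frac b\tau\Big)^{\frac12-\frac{3\sigma}8}.$$
After substituting for $\mu_b$, the exponent of $b/\tau$ is
$$\frac12-\frac{3\sigma}8-\frac38\Big(\frac54+\frac{3\sigma}8\Big)=\frac1{32}-\frac{33\sigma}{64}>0.$$
So the sum over $b$ converges. Together with (3.3), this gives
$$\mathcal K(\rho)\le C+C\delta^{3/8}\mathcal K(\rho)^2.$$
For small $\delta$, continuity in $\rho$ yields $|u|\lesssim a(\tau/t)^{3/8}$ on $\Gamma_\tau\setminus\{0\}$.

**Step 4: the vertex.** By Step 3 and (2.1), the part $s\le\tau$ of $N_Ru(0)$ is
$$\lesssim\lambda a^5\int_0^\tau(\tau/s)^{\frac38(5+\sigma)}s\,ds\lesssim\lambda a^5\tau^2=\lambda E^2a,$$
because $\frac38(5+\sigma)<2$. By (2.9) and $\int\phi_R\le E$, the part $s\ge\tau$ is $\lesssim(\lambda E^2)^{1/6}a+a$. ∎

## 4. Removing the hypothesis on the amplitude

We first show that small scaling flux forces small local energy in a suitable Lorentz frame.

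**Lemma 7.** *There is $C_1=C_1(A)\ge1$ with the following property. Let $u$ have type $(R,E,B)$ with $R\le1$, and let $Y=(t,x)\in\Gamma_{R/4}$ with $t>0$. Suppose that*
$$0<\alpha\le1,\qquad\epsilon(2t)\le\alpha E,\qquad0<\rho\le\tfrac12\alpha^2t\min(1,E).$$
*Then there is a Lorentz boost $\Lambda$ such that $Y+\Lambda\Gamma_\rho\subset\Gamma_{2t}$, and the solution $\tilde u=u(Y+\Lambda\,\cdot)$ has type*
$$\Big(\rho,\ C_1\sqrt\alpha\,E,\ B+\frac{C_1(1+E)}{\alpha\rho}\Big).$$

*Proof.* Put $Z=(1+\alpha,x/t)$ and $|Z|=\langle Z,Z\rangle^{1/2}$, so that $\sqrt{2\alpha}\le|Z|\le2$. Let $\Lambda$ be the boost taking $\partial_t$ to $n=Z/|Z|$. Since $\alpha\le\langle Z,L\rangle\le3$,
$$\alpha/2\le\langle n,L\rangle\le3/\alpha.\tag{4.1}$$
The lateral boundary of $\Lambda\Gamma_\rho$ consists of the points $sL$ with $0\le s\langle n,L\rangle\le\rho$. On it,
$$s\le\ell:=\alpha t\min(1,E)\le t.$$
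The inclusion follows by convexity.

*The energy.* Let $\tilde e$ be the local energy of $\tilde u$. By the energy identity in the boosted frame, $\tilde e(\rho)$ is the flux of $T(n,\cdot)$ through the lateral boundary. Hence
$$|Z|\,\tilde e(\rho)\le\int_{S^2}\int_0^\ell T(Z,L)\,s^2ds\,d\theta.$$
At $Y+sL$ we have $tZ=S+\alpha t\,\partial_t-sL$, and $T(L,L)\ge0$. Also $Q_{dt}(S,L)\le t+s$ there. Writing $du=\xi-u\,dt/(t+s)$ and using the positivity of $Q$, we get
$$T(S,L)\le2P(L)+2u^2/t.$$
Therefore
$$T(Z,L)\le\alpha T(\partial_t,L)+\frac2tP(L)+\frac{2u^2}{t^2}.$$
By (2.3) and Hölder's inequality,
$$|Z|\,\tilde e(\rho)\le\alpha E+4\epsilon(2t)+C(\ell/t)^2E^{1/3}\lesssim\alpha E.$$
Thus $\tilde e(\rho)\lesssim\sqrt\alpha E$.

*The pointwise inequality.* Let $Y'\in\Gamma_{\rho/2}$, and put $X=Y+\Lambda Y'\in\Gamma_{R/2}$. Then $|\tilde u(Y')|\le B+N_Ru(X)$. By (4.1), $X+sL\in Y+\Lambda\Gamma_\rho$ whenever $s\le\alpha\rho/6$. The measure $s\,ds\,d\theta$ on the null cone is Lorentz invariant. So this part of $N_Ru(X)$ is at most $N_\rho\tilde u(Y')$. By (2.10), the remaining part is $\lesssim(1+E)/(\alpha\rho)$. ∎

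Put $\delta_1=\delta/(2A^4)$. For a positive integer $k$, call $u$ **$k$-good** if it has type $(R,E,B)$, where $R$ is an integer power of two and
$$2^{3-k}\le R\le1,\qquad\lambda_k^{-1/2}\le E\le k,\qquad B\le2^{k/3},\qquad\lambda_kE\,\epsilon^*(2^{-k})\le\delta_1.$$

**Proposition 8.** *There is $k_0=k_0(A)$ such that the following hold for all $k\ge k_0$.*

*(a) If $u$ has type $(2^{-2k},C_1\lambda_k^{-1/2},2^{3k})$, then $u$ is $k'$-good for some $k'\in[9k,10k]$.*

*(b) If $u$ is $k$-good, then $|u(0)|\le2^k$.*

*Proof.* We repeatedly use $A^{-1}\le\lambda_k\lesssim k^C$ and $\lambda_{16k}\le A^4\lambda_k$, and we take $k_0$ large.

(a) Let $E=C_1\lambda_k^{-1/2}$. Lemma 4 gives
$$\sum_{k'\ge9k}\epsilon^*(2^{-k'})\lesssim E+2^{-7\sigma k}E^{1/3}\lesssim E.$$
So some $k'\in[9k,10k]$ satisfies
$$\lambda_{k'}E\,\epsilon^*(2^{-k'})\lesssim\lambda_kE^2/k\lesssim1/k.$$
For large $k$ this is at most $\delta_1$, and the other three conditions hold as well.

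(b) Suppose that $u$ is $k$-good and $|u(0)|>2^k$. Put $\tau=2^{-k}$ and $a=(E/\tau)^{1/2}$. Then $B\le a\le2^k$.

If $|u|\le2^{16k}$ on $\Omega=\Gamma_{2\tau}\cap\{t\ge\tau/2\}$, then Proposition 6 applies with $\lambda=\lambda_{16k}$. It gives $|u(0)|\lesssim k^C2^{k/2}$, which is a contradiction for large $k$. So there is $Y=(t,x)\in\Omega$ with $|u(Y)|>2^{16k}$.

Put $\alpha=(\lambda_kE^2)^{-1}\le1$ and $\rho=2^{-2k}$. Since $\tau\le2t\le4\tau$,
$$\epsilon(2t)\le2\epsilon^*(\tau)\le\frac1{\lambda_kE}=\alpha E.$$
The numbers $\alpha^{-1}$, $E$ and $E^{-1}$ are $O(k^C)$, so the condition on $\rho$ in Lemma 7 holds. That lemma gives a solution $\tilde u$ of type $(2^{-2k},C_1\lambda_k^{-1/2},2^{3k})$. By (a), $\tilde u$ is $k'$-good for some $k'\in[9k,10k]$, while
$$|\tilde u(0)|=|u(Y)|>2^{16k}\ge2^{k'}.$$

Thus $\tilde u$ is a counterexample to (b) at a level $k'\ge9k$. All its values are values of $u$ on $\Gamma_R$. Iterating, we find that $u$ is unbounded on the compact set $\Gamma_R$. This is impossible. ∎

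## 5. Proof of Theorem 1

The map $f:\dot H^1\cap\dot H^2\to H^1$ is Lipschitz on bounded sets, so (1.1) is locally well posed in $\mathcal H$. Smoothness persists, and a solution continues as long as it stays bounded. By density, finite speed of propagation and time reversal, it suffices to prove a priori bounds for $t\ge0$ and for solutions $U$ with data in $C_c^\infty$ of norm at most $D$.

### 5.1. The pointwise bound

Choose an upper bound $E=E(A,D)\ge A$ for the energy. Sobolev embedding gives $|U_{\rm lin}|\lesssim D$. The energy estimate in $\mathcal H$ gives an integer $j_0=j_0(A,D)\ge0$ such that $|U|\le C(A,D)$ for $t\le R_0:=2^{-j_0}$.

Let $t_*\ge R_0$ be in the interval of existence, and let $x_*\in\mathbb R^3$. By (2.11), $u=U(t_*-\cdot,x_*+\cdot)$ has type $(R_0,E,B)$ with $B=B(A,D)$. Fix an integer $K\ge\max(k_0,j_0+3,E)$ with $2^{K/3}\ge B$. Lemma 4 gives
$$\sum_{k\ge K}\epsilon^*(2^{-k})\le CE.$$
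By (1.2), there is $K'=K'(g,D)$ such that
$$\sum_{k=K}^{K'}\frac{\delta_1}{\lambda_kE}>CE.$$
Hence $u$ is $k$-good for some $k\in[K,K']$. Proposition 8(b) gives $|U(t_*,x_*)|\le2^{K'}$. So $U$ is global, and $|U|\le M(g,D)$.

### 5.2. Uniform bounds and scattering

The next lemma does not use (1.2).

**Lemma 9.** *Assume (G). Let $U$ be a solution on $[0,\infty)$ with data in $C_c^\infty$ of norm at most $D$, and suppose $|U|\le M$. Then (1.3) holds on $[0,\infty)$ with a constant $C(g,D,M)$.*

*Proof.* In this proof, constants may depend on $g$, $D$ and $M$. Let $\eta\in(0,1)$ be a small constant, fixed below.

*Claim.* There are $R$ and $\beta>0$, depending only on $g,D,M,\eta$, with the following property. If $t_*\ge R$ and $|U_{\rm lin}|\le\beta$ on $[t_*-R,t_*]\times\mathbb R^3$, then $\|U(t_*)\|_\infty\le\eta$.

To see this, put $\lambda=g(M+E)$. Let $m$ be a large integer, and let $R\ge2^{2m+3}$ be a power of two. For the cone at $(t_*,x_*)$, Lemma 4 gives $\tau\in\{2^m,\dots,2^{2m}\}$ with $\epsilon^*(\tau)\le CE/m$. Fix $m$ so large that
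$$C\lambda E^2/m\le\delta,\qquad C(1+\lambda E^2)E^{1/2}2^{-m/2}\le\eta.$$
Then take $R$ large and $\beta$ small, so that (2.11) gives $B\le2^{-m}\le(E/\tau)^{1/2}$. Proposition 6 proves the claim.

The free wave satisfies $\|U_{\rm lin}\|_{L^8_{t,x}}\le C$. It is also uniformly Hölder continuous in spacetime, because $\nabla_{t,x}U_{\rm lin}$ is bounded in $L^\infty_tL^6_x$. So $|U_{\rm lin}|$ exceeds $\beta$ on only a bounded number of the slabs $[n,n+1]\times\mathbb R^3$. By the claim, $[0,\infty)$ splits into a bounded number of intervals $I$, each satisfying either $|I|\le1$ or $|U|\le\eta$ on $I\times\mathbb R^3$.

If $|I|\le1$, then $\|U\|_{L^5_IL^{10}_x}\le C$, by interpolation between $L^6_x$ and $L^\infty_x$.

In the other case, let $V$ solve $V_{tt}-\Delta V+g(0)V^5=0$ with the same data as $U$ at $t_0=\inf I$. By (Q), rescaling, and interpolation with the energy bound, $\|V\|_{L^5_tL^{10}_x}\le C$. The difference $z=U-V$ satisfies
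$$|z_{tt}-\Delta z|\le C\big(|V|^4|z|+|z|^5+\eta|V|^5\big).$$
By Strichartz estimates, $X(t)=\|z\|_{L^5([t_0,t];L^{10})}$ obeys
$$X(t)\le C\int_{t_0}^t\|V\|_{10}^4\|z\|_{10}\,dt'+CX(t)^5+C\eta.$$
Split $I$ into a bounded number of subintervals on which $\|V\|_{L^5L^{10}}$ is small, and absorb the integral successively on each. This gives $X\le C'(\eta+X^5)$, with $C'$ independent of $\eta$. For small $\eta$, continuity gives $X\le1$.

Summing over the intervals gives $\|U\|_{L^5_tL^{10}_x}\le C$. Hence $\|f(U)\|_{L^1_tL^2_x}\le C$, and Strichartz estimates give $\|U\|_{L^4_tL^{12}_x}\le C$. Finally,
$$\|f(U)\|_{H^1}\le C\|U\|_{12}^4\|U\|_{\dot H^1\cap\dot H^2},\tag{5.1}$$
so the energy estimate and Gronwall's inequality bound the $\mathcal H$ norm. ∎

The bound (1.3) passes to all data in $\mathcal H$ by approximation. By (5.1), $f(U)\in L^1_tH^1_x$, so Duhamel's formula gives scattering in $\mathcal H$. This proves Theorem 1. ∎

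## 6. Proof of Theorem 2

By Lemma 9 and the reductions in Section 5, it suffices to prove $|U|\le M(g,D)$ for radial data in $C_c^\infty$. We keep $E$ and $R_0=2^{-j_0}$ from Section 5.1. We write $C_D$ for constants depending only on $A$ and $D$.

**Reduction to global solutions.** Let $\zeta$ be smooth and odd, concave and nondecreasing on $[0,\infty)$, equal to $s$ on $[0,1]$, and constant on $[2,\infty)$. For $M\ge2$, put $g_M(s)=g(M\zeta(s/M))$. Then $g_M$ is bounded, $g_M\le g$, and $g_M=g$ on $[-M,M]$.

The function $g_M$ satisfies (G) with the same $A$. Indeed, $s\zeta'(s)\le\zeta(s)$ gives the derivative condition. For $s\le M$ we have $g_M(s^2)\le g(s^2)\le Ag_M(s)$. For $s\ge M$ we have $g_M(s^2)\le g(M^2)\le Ag_M(s)$.

By Theorem 1, the solutions for $g_M$ are global. The bound proved below depends only on $A$, $D$, and a lower bound for the partial sums of $\sum\lambda_k^{-1/3}$. It is therefore uniform in $M$. Taking $M$ larger than this bound recovers the original equation. We may thus assume that $U$ is global.

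The radial Sobolev inequality gives
$$|U(t,x)|\lesssim E^{1/2}|x|^{-1/2}.\tag{6.1}$$
Fix $t_*\ge R_0$, and put $u(t,x)=U(t_*-t,x)$ on $\Gamma_{t_*}$. Write $e_k=e(2^{-k})$ and $\epsilon_k=\epsilon(2^{-k})$. Let $K=K(A,D)>\max(k_0,j_0)$ be a sufficiently large integer.

**Lemma 10.** *For $k\ge K$ and $0<\beta\le\frac12$,*
$$e_k\le C\beta^{-1}\epsilon_k+C\beta\lambda_k^{1/3}\Big(\sum_{j=j_0}^{k-1}2^{-(k-j)/2}e_j^{5/6}\Big)^2+C_D2^{-k}.\tag{6.2}$$

*Proof.* Let $t=2^{-k}$, $r=|x|$ and $v=u_t+u/t$. For radial $u$,
$$P(\partial_t)=\frac{t+r}4(v+u_r)^2+\frac{t-r}4(v-u_r)^2+tF+\frac{u^2}t.$$
Put $\chi=(\partial_t-\partial_r)(ru)=r(u_t-u_r)-u$. Then (2.4) gives
$$e_k\lesssim\beta^{-1}\epsilon_k+\int_{(1-\beta)t}^t\chi(t,r)^2\,dr.\tag{6.3}$$

Fix $r\in[t/2,t]$. We integrate the equation $(\partial_t+\partial_r)\chi=-rf(u)$ along the line $t'-r'=t-r$, from $t'=t$ to $t'=t_*$. If $(U_0,U_1)$ are the data, then
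$$\chi(t_*,r')=-r'U_1-\partial_{r'}(r'U_0).$$
This function has norm $O(D)$ in $H^1(0,\infty)$, so it is $O(D)$ pointwise.

The line is a ray of the cone with vertex $(t-r,0)$, with parameter $s=r'\ge t'/2$. By symmetry, $\phi_b$ does not depend on $\theta$, so (2.5) gives $\phi_b\le e(b)$. By (6.1), $|u|\le2^k$ on the segment, provided $K$ is large.

By (2.2) and (2.8), the portion $2^{-j-1}\le t'\le2^{-j}$ contributes $\lesssim\lambda_k^{1/6}e_j^{5/6}2^{j/2}$. By (2.10) and symmetry, the portion $t'\ge R_0$ contributes at most $C_D$. Hence
$$|\chi(t,r)|\le C_D+C\lambda_k^{1/6}\sum_{j=j_0}^{k-1}2^{j/2}e_j^{5/6}.$$
Inserting this in (6.3) proves (6.2). ∎

**Lemma 11.** *If $e_k>\lambda_k^{-1/2}$ for all $k\in[K,K']$, then $\sum_{k=K}^{K'}\lambda_k^{-1/3}\le C_D$.*

*Proof.* For $i\ge0$, put $E_i=2^{-i}E$ and
$$I_i=\{k\in[K,K']:E_i/2<e_k\le E_i\}.$$
Since $e_k$ is nonincreasing, these sets are intervals of integers, and they partition $[K,K']$. By hypothesis,
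$$\lambda_k^{-1/3}\le E_i^{2/3}\qquad(k\in I_i).\tag{6.4}$$

Suppose $I_i$ is nonempty, and let $k_i=\min I_i$. Let $n_i=n_0(1+i)$, where $n_0=n_0(A,D)$ is a large integer. Consider $k\in I_i$ with $k\ge k_i+n_i$. The last term in (6.2) is at most $E_i/8$. Splitting the sum in (6.2) at $j=k_i$ shows that it is
$$\lesssim E_i^{5/6}+2^{-n_i/2}E^{5/6}\lesssim E_i^{5/6}.$$
Choose $\beta=c\lambda_k^{-1/3}E_i^{-2/3}$, where $c=c(A)\le\frac12$ is small. This choice is allowed by (6.4), and it makes the middle term of (6.2) at most $E_i/8$. Therefore
$$\lambda_k^{-1/3}E_i^{1/3}\lesssim\epsilon_k.\tag{6.5}$$

On the other hand, Lemma 4 applied on $\Gamma_{2^{-k_i}}$, with energy bound $E_i$, gives
$$\sum_{k\ge k_i+n_i}\epsilon_k\lesssim E_i+2^{-\sigma n_i}E_i^{1/3}\lesssim E_i.$$
Use (6.4) for the first $n_i$ elements of $I_i$, and (6.5) for the others. We obtain
$$\sum_{k\in I_i}\lambda_k^{-1/3}\le(n_i+C)E_i^{2/3}.$$
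The sum of the right side over $i\ge0$ is at most $C_D$. ∎

By (1.4) and Lemma 11, there is $K'=K'(g,D)$ such that, for every $t_*\ge R_0$, some $k\in[K,K']$ satisfies $e_k\le\lambda_k^{-1/2}$.

Now let $(t_1,x_1)$ be a point with $t_1\ge R_0$. If $|x_1|\ge2^{-K'-1}$, then (6.1) bounds $U(t_1,x_1)$.

Otherwise, take $t_*=t_1+|x_1|$ and choose $k$ as above. The point $(t_1,x_1)$ corresponds to $Y=(|x_1|,x_1)$, and $Y+\Gamma_{2^{-2k}}\subset\Gamma_{2^{-k}}$. So the solution
$$u(Y+\cdot)=U(t_1-\cdot,x_1+\cdot)$$
has local energy at most $\lambda_k^{-1/2}$ at height $2^{-2k}$. By (2.11), and since $K$ is large, it has type $(2^{-2k},C_1\lambda_k^{-1/2},2^{3k})$. Proposition 8(a) and (b) give $|U(t_1,x_1)|\le2^{10K'}$.

Hence $|U|\le M(g,D)$, and Theorem 2 follows. ∎
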